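\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\level}{level}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Nearly linear construction of Jacobi matrices
based on local hierarchical updates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{Jacobi matrix} of a discrete measure contains the recurrence
coefficients of its orthogonal polynomials. Computing it from $n$ nodes
and weights is the classical inverse eigenvalue problem. The known
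stable algorithms take $\Oh(n^2)$ operations, while the faster algebraic
algorithms work with exponentially ill-conditioned quantities.

We show that the problem has nearly linear bit complexity. If nodes and
weights are given with $b$ bits, all coefficients can be computed with
relative error $2^{-b}$ in $n\,b^{\Oh(1)}$ bit operations. The algorithm
is deterministic and requires no regularity of the measure. It finds a
well-conditioned Newton basis by local updates of an
$\mathcal H^2$-representation and orthogonalizes it by a recursive block
factorization.

The same bound holds for the orthogonal polynomial transform and for
weighted polynomial least squares problems of any degree. A symmetric
matrix of bandwidth $m$ can be reduced to tridiagonal form with backward
error $2^{-b}$ in $n\,m^2\,b^{\Oh(1)}$ bit operations.
\end{abstract}

\section{Introduction}

We consider distinct real nodes $x_1,\dots,x_n$, positive weights
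$w_1,\dots,w_n$, and the inner product
\[
  \langle f,g\rangle=\sum_{i=1}^n w_i f(x_i)g(x_i)
\]
for polynomials of degree less than $n$. Let $\pi_k$ be the monic
orthogonal polynomial of degree $k-1$, and let
$h_k:=\langle\pi_k,\pi_k\rangle$. The matrix $Q$ with the entries
$Q_{ik}:=\sqrt{w_i/h_k}\,\pi_k(x_i)$ is orthogonal, and
\[
  J:=Q^*DQ,\qquad D:=\diag(x_1,\dots,x_n),
\]
is tridiagonal. It is called the \emph{Jacobi matrix}. We denote its
diagonal entries by $\alpha_k$, and its subdiagonal entries are
$\beta_k=\sqrt{h_{k+1}/h_k}$.

Our goal is to compute $J$. This task arises in polynomial data fitting,
in the construction of Gauss quadrature rules and in inverse spectral
problems \cite{BG87,Ga04}. It is also the task of carrying out $n$ steps
of the Lanczos method for a diagonal matrix.

De Boor and Golub \cite{dBG78} and Gragg and Harrod \cite{GH84} gave
algorithms that take $\Oh(n^2)$ floating-point operations. The second
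one chases bulges by plane rotations, like the classical reduction of a
matrix of bandwidth $m$ to tridiagonal form in $\Oh(n^2m)$ operations
\cite{Sc68}.

The entries of $J$ determine a continued fraction for
$\sum_i w_i/(x-x_i)$, so the fast Euclidean algorithm \cite{BGY80} finds
them in $\Oh(n\log^2n)$ exact operations. But it works with moments or
monomial coefficients, and the underlying Hankel matrices have condition
numbers that grow exponentially with $n$ \cite{Be00}. We know of no
subquadratic bound for its bit complexity.

Faster numerical methods exist for special measures, e.g., for analytic
densities on a few intervals \cite{BT24} and for suitable modifications
of classical weights \cite{GRS24}. If $J$ is \emph{already known}, $Q$
can be applied quickly \cite{Ty10}. For general measures it has, to our
knowledge, remained open whether $J$ can be computed accurately in
subquadratic time.

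In this paper, we solve this problem in nearly linear time. Let
$b\geq2$. After an affine transformation and rounding, we assume that
\begin{equation}\label{eq:input}
\begin{gathered}
  \text{the nodes are distinct multiples of $2^{-b}$ in $[1,2)$,}\\
  \text{the weights are floating-point numbers with $b$-bit mantissas
  and $b$-bit exponents.}
\end{gathered}
\end{equation}
This implies $n\leq2^b$. The nodes may form clusters, and the weights
may differ by exponentially large factors. We compute all $\alpha_k$,
$\beta_k$ and $h_k$ with relative error $2^{-b}$ in $n\,b^{\Oh(1)}$ bit
operations on a random access machine (Theorem~\ref{th:total}). For
$b=\Oh(\log n)$ this is optimal up to logarithmic factors.

Our method is related to the local update of B\"orm and Reimer \cite{BR14}.
They reduce a triangular factorization to low-rank updates of an
$\mathcal H^2$-matrix. Each update appends columns to the representation
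of one block, and the nested bases pass it on to other levels
implicitly. We loosely adapt this principle in the pivot search, where each
elimination step becomes a few local updates that are passed on only
when they could affect the next pivot. The subsequent factorization resembles theirs in that
each step of the recursion appends two columns to a compressed
representation and has a cost proportional to the size of its block.

Other ingredients are also due to earlier work. Leja orderings were used
to stabilize Newton interpolation by Reichel \cite{Re90} and related to
partial pivoting by Higham \cite{Hi90}. Triangular factors of the
eigenvector matrix serve as coordinates for Jacobi matrices in
\cite{LST08}. Theorem~\ref{th:condition} is a weighted variant of an
estimate by Andrievskii and Nazarov \cite{AN22}, and its proof follows
their idea of averaging chains of Leja inequalities. Generators,
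recursive Schur complements and continuation in a shift are standard
tools for matrices with displacement structure \cite{BA80,Pa01}. We add
the fast pivot search and a recursion that stays on the original nodes
and passes every error through only $\Oh(\log n)$ steps.

Section~\ref{se:h2} introduces the matrix representations, and
Section~\ref{se:algebra} reduces the problem to a block factorization.
Section~\ref{se:pivoting} shows that pivoting makes this factorization
well-conditioned, and Section~\ref{se:local} finds the pivots by local
updates. Section~\ref{se:complexity} estimates errors and complexity,
and the last section treats band matrices. Throughout, $\|\cdot\|$ is
the Euclidean or spectral norm and $\log$ is the natural logarithm.

\section[H2-matrices]{$\mathcal H^2$-matrices}\label{se:h2}

We need only a one-dimensional instance of $\mathcal H^2$-matrices
\cite{Bo10}. Let $p:=b+1$.

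\begin{definition}[Clusters and blocks]
A \emph{cluster} of level $\ell\in\{0,\dots,p\}$ is an interval
$t=[1+j2^{-\ell},1+(j+1)2^{-\ell})$ that contains a node. Its
\emph{sons} are the clusters of level $\ell+1$ contained in it.

Two clusters of the same level are \emph{neighbours} if they coincide or
touch. A pair $(t,s)$ is an \emph{admissible block} if $t$ and $s$ are
not neighbours, but their fathers are.
\end{definition}

Every leaf contains one node, and different leaves are never neighbours.
Hence every pair $(x_i,x_j)$ with $i\neq j$ lies in exactly one
admissible block. For each $s$ there are at most three admissible blocks
$(t,s)$.

\begin{definition}[Cluster basis]
Let $c_t$ be the midpoint and $r_t$ the radius of $t$, and let
$\xi_t(x):=(x-c_t)/r_t$. The \emph{cluster basis} of degree $q$ consists
of the matrices $V_t:=(\xi_t(x_i)^\nu)_{x_i\in t,\,0\leq\nu\leq q}$.
\end{definition}

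For a son $t'$ of $t$ we have $\xi_t=(\xi_{t'}\pm1)/2$. The rows of
$V_t$ belonging to $t'$ are therefore given by $V_{t'}E_{t'}$, where the
\emph{transfer matrix} $E_{t'}$ performs this substitution on
coefficient vectors. Its entries are multiples of $2^{-q}$, and it does
not increase the $\ell^1$-norm.

The following lemma is the fast multipole method \cite{GR87} in the bit
model. It applies to every subset of the nodes as well.

\begin{lemma}[Fast summation]\label{le:sum}
Let $K(x,y)$ be one of $\log|x-y|$, $(x-y)^{-1}$ and $(x-y)^{-2}$. Let
$\mu\geq b$ and $|f_j|\leq2^\mu$ for all $j$. All sums
$\sum_{j\neq i}K(x_i,x_j)f_j$ can be computed with absolute error
$2^{-\mu}$ in $n\,\mu^{\Oh(1)}$ bit operations.
\end{lemma}

\begin{proof}
For an admissible block $(t,s)$ we have $|c_t-c_s|\geq4r_t\geq2^{-b}$
and
\[
  x-y=(c_t-c_s)(1+\zeta),\qquad
  \zeta=\frac{r_t}{c_t-c_s}\,(\xi_t(x)-\xi_s(y)),\qquad|\zeta|\leq1/2
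\]
for $x\in t$, $y\in s$. We truncate the power series of $K$ in $\zeta$
at a degree $q=\Oh(\mu)$ and round its coefficients with respect to
$\xi_t,\xi_s$ to $\Oh(\mu)$ bits. This approximates the block by
$V_tS_{t,s}V_s^*$ with entrywise error $2^{-2\mu-b-1}$. After rounding
$f$ to $\Oh(\mu)$ bits, we apply these factors exactly, using dyadic
numbers with $\Oh(\mu^2)$ bits. Each node lies in $p+1$ clusters, and
the bound follows.
\end{proof}

The matrices in our factorization are described by their commutators
with $D$. For an index set $\tau$ we write $D_\tau:=D|_{\tau\times\tau}$,
and $\one$ is the vector of ones.

\begin{definition}[Generators]
Let $X,Y\in\R^{\tau\times\ell}$ and $g\in\R^\tau$. We call $(X,Y,g)$
\emph{generators} of $M\in\R^{\tau\times\tau}$ if
\[
  D_\tau M-MD_\tau=XY^*-YX^*,\qquad M\one=g.
\]
\end{definition}

Every triple generates exactly one matrix. Its off-diagonal entries are
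\[
  M_{ij}=\frac{(XY^*-YX^*)_{ij}}{x_i-x_j},
\]
so $M$ is symmetric, and $g$ fixes the diagonal. This formula has two
consequences.

First, a product with $M$ takes $\Oh(\ell)$ fast summations and diagonal
scalings. In effect, $M$ is approximated by an $\mathcal H^2$-matrix
whose cluster basis consists of copies of $V_t$ scaled by the columns of
$X$ and $Y$.

Second, if the generators have norm at most $\Gamma\geq2^b$, then
$\|M\|\leq\Gamma^{\Oh(1)}$, and changing the generators by $\eta\leq1$
changes $M$ by at most $\Gamma^{\Oh(1)}\eta$.

\section{Algebraic operations}\label{se:algebra}

The matrix $J$ does not depend on the numbering of the nodes. In this
section the numbering is arbitrary. We define
\[
  u_k(i):=\sqrt{w_i}\prod_{j<k}(x_i-x_j),\qquad
  L_{ik}:=\frac{u_k(i)}{u_k(k)}.
\]
The matrix $L$ is unit lower triangular, and its columns represent a
scaled Newton basis.

\paragraph{Reduction to pivots.}
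Let $L^*L=R^*R$ be the Cholesky factorization, with the pivots
$d_k:=R_{kk}^2$. The component of the $k$-th column of $L$ orthogonal to
the preceding columns is $(\sqrt{w_i}\,\pi_k(x_i)/u_k(k))_i$, so
\begin{equation}\label{eq:Q}
  h_k=u_k(k)^2d_k,\qquad Q=LR^{-1}\Sigma,\qquad
  \Sigma:=\diag(\sign u_k(k)).
\end{equation}
Let $d_k'$ denote the pivots of $L^*DL=R^*\Sigma J\Sigma R$. Comparing
leading principal minors shows that $\varrho_k:=d_k'/d_k$ are the pivots
of $J$. Therefore
\begin{equation}\label{eq:coefficients}
  \beta_k^2=\frac{h_{k+1}}{h_k},\qquad\alpha_1=\varrho_1,\qquad
  \alpha_{k+1}=\varrho_{k+1}+\frac{\beta_k^2}{\varrho_k}.
\end{equation}
All terms are positive, so these formulas amplify small relative errors
only by a constant factor. It remains to compute $u_k(k)$ and the pivots
of $L^*BL$ for $B\in\{I,D\}$.

\paragraph{Block recursion.}
From now on let $L^*BL=R^*R$ for one of the two choices of $B$. We
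bisect $\{1,\dots,n\}$ recursively and call the resulting sets
\emph{ranges}. They form a tree of depth at most $b$, which is unrelated
to the cluster tree. For a range $\tau$ we let
\[
  L_\tau:=L|_{\tau\times\tau},\quad R_\tau:=R|_{\tau\times\tau},\quad
  \Phi_\tau:=L_\tau R_\tau^{-1},\quad
  M_\tau:=(\Phi_\tau\Phi_\tau^*)^{-1}.
\]
At the root we have $M_\tau=B$, with empty matrices $X,Y$ and $g=B\one$
as generators. At a leaf $\tau=\{k\}$, the number $M_\tau=R_{kk}^2$ is
the required pivot.

Let $\tau$ have the sons $\tau_1=\{k_0,\dots,k_1-1\}$ and
$\tau_2=\{k_1,\dots,k_2-1\}$. We write
\[
  L_\tau=F\begin{pmatrix}L_{\tau_1}&\\&L_{\tau_2}\end{pmatrix},\qquad
  F:=\begin{pmatrix}I&\\C&I\end{pmatrix},\qquad
  C:=L|_{\tau_2\times\tau_1}L_{\tau_1}^{-1}.
\]
The columns of $L$ with indices in $\tau_1$ span the vectors
$(u_{k_0}(i)P(x_i))_i$ for polynomials $P$ of degree less than
$\#\tau_1$. The matrix $C$ maps the entries of such a vector on $\tau_1$
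to its entries on $\tau_2$. Lagrange interpolation gives
\begin{equation}\label{eq:cauchy}
  C_{ji}=\frac{y_jz_i}{x_j-x_i},\qquad
  y_j:=\frac{u_{k_1}(j)}{u_{k_1}(k_1)},\qquad
  z_i:=\frac{u_{k_1}(k_1)}
  {u_{k_0}(i)\prod_{l\in\tau_1\setminus\{i\}}(x_i-x_l)}
\end{equation}
for $j\in\tau_2$, $i\in\tau_1$. Extending $y$ and $z$ by zero to vectors
$\hat y,\hat z\in\R^\tau$, we obtain
\begin{equation}\label{eq:DF}
  D_\tau F-FD_\tau=\hat y\hat z^*.
\end{equation}

\begin{lemma}[Recursion]\label{le:recursion}
Let $M':=F^*M_\tau F$, with blocks indexed by the two sons. Then
$M'_{11}=M_{\tau_1}$. With
\[
  H:=M_{\tau_1}^{-1}M'_{12},\qquad Z:=\begin{pmatrix}-H\\I\end{pmatrix}
\]
we have $M_{\tau_2}=Z^*M'Z$ and
\begin{equation}\label{eq:Phi}
  \Phi_\tau=F\begin{pmatrix}I&-H\\&I\end{pmatrix}
  \begin{pmatrix}\Phi_{\tau_1}&\\&\Phi_{\tau_2}\end{pmatrix}.
\end{equation}
If $(X,Y,g)$ generate $M_\tau$ and
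\[
  X':=\begin{pmatrix}F^*X&F^*M_\tau\hat y\end{pmatrix},\qquad
  Y':=\begin{pmatrix}F^*Y&\hat z\end{pmatrix},
\]
then $(X'|_{\tau_1},Y'|_{\tau_1},M'_{11}\one)$ generate $M_{\tau_1}$,
and $(Z^*X',Z^*Y',Z^*M'Z\one)$ generate $M_{\tau_2}$.
\end{lemma}

\begin{proof}
The matrix $\Phi_\tau^{-1}F=R_\tau\diag(L_{\tau_1},L_{\tau_2})^{-1}$ is
block upper triangular with the diagonal blocks $\Phi_{\tau_1}^{-1}$ and
$\Phi_{\tau_2}^{-1}$. Hence (\ref{eq:Phi}) holds for some matrix $H$,
and it implies
\[
  M'=\begin{pmatrix}I&\\H^*&I\end{pmatrix}
  \begin{pmatrix}M_{\tau_1}&\\&M_{\tau_2}\end{pmatrix}
  \begin{pmatrix}I&H\\&I\end{pmatrix},\qquad
  M'Z=\begin{pmatrix}0\\M_{\tau_2}\end{pmatrix}.
\]
This identifies $H$, $M_{\tau_1}$ and $M_{\tau_2}$. By (\ref{eq:DF}),
\begin{align*}
  D_\tau M'-M'D_\tau
  &=(F^*D_\tau-\hat z\hat y^*)M_\tau F
    -F^*M_\tau(D_\tau F-\hat y\hat z^*)\\
  &=X'Y'^*-Y'X'^*.
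\end{align*}
Restricting this equation to $\tau_1\times\tau_1$ gives the generators
of $M_{\tau_1}$. Multiplying it by $Z^*$ and $Z$ gives those of
$M_{\tau_2}$, since $Z^*D_\tau M'Z=D_{\tau_2}M_{\tau_2}$.
\end{proof}

As in \cite{BR14}, the update is represented exactly by appending
columns. Each of $X,Y$ gains one column per level and has at most $b$
columns, so we never have to recompress.

\section{Pivoting}\label{se:pivoting}

For a general numbering, $L$ is exponentially ill-conditioned. We
prevent this by approximate partial pivoting. For $i\geq k$ let
$\varphi_k(i):=\log|u_k(i)|$, so that
\begin{equation}\label{eq:potential}
  \varphi_{k+1}(i)=\varphi_k(i)+\log|x_i-x_k|
  \qquad\text{for all }i>k.
\end{equation}

\begin{definition}[Leja ordering]
Let $\gamma\geq0$. The numbering is a \emph{$\gamma$-Leja ordering} if
\begin{equation}\label{eq:leja}
  \varphi_k(i)\leq\varphi_k(k)+\gamma
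  \qquad\text{for all }1\leq k\leq i\leq n.
\end{equation}
\end{definition}

This means $|L_{ik}|\leq e^\gamma$. For general triangular matrices,
such a bound does not exclude an exponentially large inverse. Here it
does, because the nodes lie on a line.

\begin{theorem}[Inverse of the Newton basis]\label{th:condition}
For a $\gamma$-Leja ordering and arbitrary positive weights, all entries
of $L^{-1}$ have modulus at most $\exp((8b+1)(\gamma+b))$.
\end{theorem}

\begin{proof}
Let $k<m$ and $\delta_j:=x_j-x_k$. The formula for divided differences
gives
\begin{equation}\label{eq:inverse}
  \log|(L^{-1})_{mk}|
  =\varphi_m(m)-\varphi_k(k)-\sum_{j=k+1}^m\log|\delta_j|.
\end{equation}
We run through $j=m,m-1,\dots,k+1$ and keep two reference indices
$i^+,i^-\in\{j,\dots,m\}$ with $a^+:=\delta_{i^+}>0$ and
$a^-:=-\delta_{i^-}>0$. One of them may be missing, and then we set the
corresponding distance to $\infty$. Using the references at stage $j$,
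we define
\[
  \Psi_j:=\lambda\varphi_j(i^+)+(1-\lambda)\varphi_j(i^-),\qquad
  \lambda:=\frac{a^-}{a^-+a^+}.
\]
Here $\lambda=1$ if $a^-=\infty$ and $\lambda=0$ if $a^+=\infty$, and
terms with weight zero are omitted. At stage $m$ the only reference is
$m$, so $\Psi_m=\varphi_m(m)$.

Let $k<j<m$. By symmetry we assume $\delta_j>0$. With the references of
stage $j+1$, equation (\ref{eq:potential}) yields
\begin{align*}
  \Psi_{j+1}&=\lambda\varphi_j(i^+)+(1-\lambda)\varphi_j(i^-)+\Delta,\\
  \Delta&:=\lambda\log|\delta_j-a^+|+(1-\lambda)\log(\delta_j+a^-).
\end{align*}

\emph{Case 1: $\delta_j\geq4a^+/5$.}
We keep the references. Let $\sigma:=a^+/\delta_j\in(0,5/4]$. If $a^-$
is finite, we have $(1-\lambda)a^-=\lambda a^+$ and therefore
$(1-\lambda)\log(1+a^-/\delta_j)\leq\lambda\sigma$. Otherwise this term
is absent. In both cases
\[
  \Delta-\log\delta_j\leq\lambda\,(\log|1-\sigma|+\sigma)\leq0,
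\]
since $|1-\sigma|e^\sigma\leq1$ on $[0,5/4]$. Hence
$\Psi_{j+1}\leq\Psi_j+\log|\delta_j|$.

\emph{Case 2: $\delta_j<4a^+/5$.}
We replace $i^+$ by $j$. The new weight $\lambda'$ is at least
$\lambda$. Applying (\ref{eq:leja}) to the old $i^+$ with weight
$\lambda$ and to $i^-$ with weight $\lambda'-\lambda$, we find
\[
  \lambda\varphi_j(i^+)+(1-\lambda)\varphi_j(i^-)
  \leq\lambda'(\varphi_j(j)+\gamma)+(1-\lambda')\varphi_j(i^-)
  \leq\Psi_j+\gamma.
\]
All distances between nodes lie in $[2^{-b},1)$, so
$\Delta\leq0\leq\log|\delta_j|+b$. Hence
$\Psi_{j+1}\leq\Psi_j+\log|\delta_j|+\gamma+b$.

Case~2 reduces a reference distance by a factor of at least $5/4$. It
occurs at most $1+b\log2/\log(5/4)\leq4b$ times on each side of $x_k$.
Finally, (\ref{eq:potential}) and (\ref{eq:leja}) imply
\[
  \Psi_{k+1}\leq\varphi_k(k)+\gamma
  \leq\varphi_k(k)+\log|\delta_m|+\gamma+b.
\]
Adding these inequalities bounds (\ref{eq:inverse}) by
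$(8b+1)(\gamma+b)$.
\end{proof}

\section{Local updates}\label{se:local}

A Leja ordering is built by selecting a node with almost maximal
potential $\varphi_k$ and then applying (\ref{eq:potential}). Done
explicitly, this takes quadratic time. We instead split each step into
local updates of single clusters, which their descendants inherit
through the transfer matrices.

We store a number $g_i$ for every node and a polynomial $P_t$ of degree
at most $q$ for every cluster. Before the $k$-th selection, we maintain
\begin{equation}\label{eq:invariant}
  \Bigl|g_i+\sum_{t\ni x_i}P_t(\xi_t(x_i))-\varphi_k(i)\Bigr|\leq1
\end{equation}
for all nodes not yet selected. Initially $P_t=0$, and $g_i$
approximates $\frac12\log w_i$ with error at most $1/2$. For
$P(\xi)=\sum_\nu a_\nu\xi^\nu$ we use the seminorm
\[
  \var(P):=\sum_{\nu\geq1}\nu|a_\nu|,
\]
which satisfies $|P(\xi)-P(0)|\leq\var(P)$ on $[-1,1]$.

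\paragraph{Updating a cluster.}
Suppose that $x_k$ has been selected. For every admissible block $(t,s)$
with $x_k\in s$ and all $x\in t$ we have
\[
  \log|x-x_k|=\log|c_t-x_k|+\log(1+\theta\xi_t(x)),\qquad
  \theta:=\frac{r_t}{c_t-x_k},\quad|\theta|\leq1/3.
\]
We add the Taylor polynomial of this function to $P_t$. With degree
$q=\Oh(b)$ and coefficients rounded towards zero to $\Oh(b)$ bits, its
error is at most $2^{-b-1}$. Every other node lies in exactly one of
these clusters $t$. Since $n\leq2^b$, the bound (\ref{eq:invariant})
holds for all steps.

There are at most $3(p+1)$ updates per selection. Each of them increases
$\var(P_t)$ by at most $\sum_{\nu\geq1}3^{-\nu}=1/2$.

\paragraph{Passing an update to the sons.}
As long as there is a cluster with $\var(P_t)>1$, we \emph{flush} it. If
$t$ is not a leaf, we add $P_t((\xi\pm1)/2)$ to the polynomials of its
sons, using the transfer matrices. If $t$ is the leaf containing $x_i$,
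we add $P_t(\xi_t(x_i))$ to $g_i$. Then we set $P_t:=0$. This leaves the
left-hand side of (\ref{eq:invariant}) unchanged.

The number $\var(P)$ is the $\ell^1$-norm of the coefficients of $P'$.
By the chain rule, each son receives a polynomial of seminorm at most
$\var(P_t)/2$. Therefore every flush reduces the non-negative quantity
\[
  \Omega:=\sum_t(p+1-\level(t))\var(P_t)
\]
by at least $\var(P_t)>1$. The updates of one selection increase
$\Omega$ by at most $\frac32(p+1)^2$, so the total number of flushes is
$\Oh(nb^2)$.

\paragraph{Selecting a node.}
After flushing, (\ref{eq:invariant}) implies that
$g_i+\sum_{t\ni x_i}P_t(0)$ differs from $\varphi_k(i)$ by at most
$p+2$. We select a remaining node that maximizes this estimate. It
satisfies (\ref{eq:leja}) with $\gamma=2(p+2)=2b+6$.

To find it, we store $\omega_t:=P_t(0)+g_i$ at the leaf of a remaining
node $x_i$, and $\omega_t:=-\infty$ at the leaf of a selected node. For
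all other clusters, $\omega_t$ is $P_t(0)$ plus the largest value of a
son. Following maximal sons from the root leads to the required node.
After an update, flush or selection, these numbers are repaired along at
most two paths to the root.

Once the Taylor coefficients have been rounded, all computations are
exact. Each contribution passes through at most $p$ transfer matrices
and does not grow in the $\ell^1$-norm, so $\Oh(b^2)$ bits per number
suffice. We have shown the following result.

\begin{theorem}[Complexity, pivoting]\label{th:pivoting}
A $(2b+6)$-Leja ordering can be computed in $n\,b^{\Oh(1)}$ bit
operations.
\end{theorem}

\section{Complexity of the factorization}\label{se:complexity}

We number the nodes according to Theorem~\ref{th:pivoting}. By
Theorem~\ref{th:condition}, there is a number $\kappa=2^{\Oh(b^2)}$ with
$\kappa\geq2^b$ and $\|L\|,\|L^{-1}\|\leq\kappa$. Since $I\leq B\leq2I$,
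we have $\|R\|^2\leq2\kappa^2$ and $\|R^{-1}\|\leq\kappa$. The matrices
$L_\tau^{\pm1}$ and $R_\tau^{\pm1}$ are submatrices of $L^{\pm1}$ and
$R^{\pm1}$, so
\begin{equation}\label{eq:bounds}
  \kappa^{-4}I\leq M_\tau\leq2\kappa^4I,\qquad\|C\|\leq\kappa^2,\qquad
  \|y\|\leq\kappa,\qquad\|z\|\leq\kappa^2.
\end{equation}
For the last two bounds we use $y_j=L_{jk_1}$ and
$z_i=(x_{k_1}-x_i)C_{k_1i}$.

\paragraph{Linear systems.}
Lemma~\ref{le:recursion} requires us to solve systems with $M_{\tau_1}$.
If we used the factorization computed for the first son, errors could be
amplified along a chain of $n$ steps. We avoid this with a solver that
needs only the generators.

\begin{lemma}[Complexity, linear systems]\label{le:solve}
Let $\mu\geq b$. Let $M\in\R^{\tau\times\tau}$ have generators with at
most $b$ columns, norm at most $2^\mu$ and entries of $\Oh(\mu)$ bits.
Assume $2^{-\mu}I\leq M\leq2^\mu I$ and $\|f\|\leq2^\mu$. Then $M^{-1}f$
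can be computed with error $2^{-\mu}$ in $\#\tau\,\mu^{\Oh(1)}$ bit
operations.
\end{lemma}

\begin{proof}
Let $(X,Y,g)$ be the generators, and define
\[
  M_{-1}:=2^{\mu+1}I,\qquad
  M_j:=M+2^{\mu-j}I\quad(0\leq j\leq2\mu),\qquad M_{2\mu+1}:=M.
\]
These matrices commute and satisfy $M_{j-1}/2\leq M_j\leq M_{j-1}$, so
$\|I-M_{j-1}^{-1}M_j\|\leq1/2$.

Suppose that we have generators of a matrix $P$ with
$\|P-M_{j-1}^{-1}\|\leq2^{-\mu-3}$. This is trivial for $j=0$. Then
$\|I-PM_j\|\leq3/4$. For any right-hand side $f'$ of norm
$2^{\Oh(\mu)}$ and any constant $c$, the iteration
$v\gets v+P(f'-M_jv)$ reaches the error $2^{-c\mu}$ in $\Oh(\mu)$ steps.
It suffices to evaluate the products to $\Oh(\mu)$ bits with
Lemma~\ref{le:sum}, because the contraction also damps the evaluation
errors.

For $N:=M_j^{-1}$ we have
\[
  D_\tau N-ND_\tau=N(MD_\tau-D_\tau M)N=(NY)(NX)^*-(NX)(NY)^*.
\]
Hence $(NY,NX,N\one)$ generate $N$, and we approximate them by solving
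at most $2b+1$ systems. Their norms are $2^{\Oh(\mu)}$, so a constant
$c$ independent of $j$ ensures that the approximations generate a matrix
within $2^{-\mu-3}$ of $N$. This is the next matrix $P$. After
$2\mu+2$ stages we can solve systems with $M$.
\end{proof}

\paragraph{The vectors $y$ and $z$.}
We pass the numbers $\varphi_{k_0}(i)$ and $\sign u_{k_0}(i)$ for
$i\in\tau$ down the tree of ranges. One fast summation on $\tau$ gives
\[
  \sum_{l\in\tau_1\setminus\{i\}}\log|x_i-x_l|
  \qquad\text{for all }i\in\tau.
\]
The signs of the corresponding products follow by sorting and counting.
From these data we obtain the values for the second son, and also the
signs and logarithms of all $y_j$ and $z_i$ in (\ref{eq:cauchy}). The
first son inherits its values unchanged.

Absolute errors of the logarithms are merely added over at most $b$
levels. In view of (\ref{eq:bounds}), we can therefore compute $y$ and
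$z$ with error $2^{-\mu}$ in $\#\tau\,(b+\mu)^{\Oh(1)}$ bit operations.
At the leaves we obtain $u_k(k)$ with relative error $2^{-\mu}$.

\paragraph{Error propagation.}
By (\ref{eq:bounds}), the matrices $F$, $M'$, $H$ and $Z$ have norm
$\kappa^{\Oh(1)}$. Applying Lemma~\ref{le:recursion} on at most $b$
levels shows that all exact generators have norm $\kappa^{\Oh(b)}$. Let
$\Gamma=2^{\Oh(b^3)}$ be a common bound for these norms and for
$2\kappa^4$.

We evaluate the formulas of Lemma~\ref{le:recursion} from the root to
the leaves. Products with $M_\tau$, $F$, $M'$ and their blocks or
transposes are computed by Lemma~\ref{le:sum}. We first compute the
generators of $M_{\tau_1}$, and then use them in Lemma~\ref{le:solve} to
apply $Z$ and $Z^*$. Each range takes $\Oh(b)$ products and solves. We
compute each of these, as well as $y$ and $z$, with error at most
$\eta:=2^{-\mu}$.

Let $\epsilon_\tau\geq\eta$ bound the error in the generators of
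$M_\tau$. The generators of both sons are obtained from $X,Y,g,y,z$ by a
fixed number of matrix operations of the following kinds:
\begin{itemize}
  \item forming a matrix from generators or by (\ref{eq:cauchy}),
  \item sums, products, and extraction or concatenation of blocks,
  \item inversion of $M_{\tau_1}$.
\end{itemize}
The exact arguments have norm $\Gamma^{\Oh(1)}$, and
$\|M_{\tau_1}^{-1}\|\leq\Gamma$. Each operation is therefore Lipschitz
continuous with constant $\Gamma^{\Oh(1)}$ in a neighbourhood of radius
$\Gamma^{-\Oh(1)}$ of its exact arguments. Consequently there is an
absolute constant $c_0$ such that $\epsilon_\tau\leq\Gamma^{-c_0}$
allows us to take
\begin{equation}\label{eq:propagation}
  \epsilon_{\tau_1}=\epsilon_{\tau_2}=\Gamma^{c_0}\epsilon_\tau.
\end{equation}
We choose $c_0$ so large that the symmetric matrix generated by the
computed generators for $\tau_1$ is within $\Gamma^{-1}/2$ of
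$M_{\tau_1}$. It is then positive definite, and Lemma~\ref{le:solve}
applies to it.

The generators at the root are exact, so (\ref{eq:propagation}) gives
$\epsilon_\tau\leq\Gamma^{c_0b}\eta$ for all ranges. For any constant
$c_1$, a choice of $\mu=\Oh(b^4)$ makes this smaller than
$\Gamma^{-c_1b}$. For $c_1\geq c_0$, it also ensures the condition
$\epsilon_\tau\leq\Gamma^{-c_0}$ on every level.

\begin{theorem}[Total complexity]\label{th:total}
Let nodes and weights satisfy (\ref{eq:input}). A deterministic
algorithm computes all $\alpha_k$, $\beta_k$ and $h_k$ with relative
error at most $2^{-b}$ in $n\,b^{\Oh(1)}$ bit operations.

Within the same bound, it computes $Qf$ and $Q^*f$ with error at most
$2^{-b}$ for any vector $f$ with $\|f\|\leq1$.
\end{theorem}

\begin{proof}
We compute the ordering by Theorem~\ref{th:pivoting} and run the
recursion for $B=I$ and $B=D$. A range $\tau$ takes $\#\tau\,b^{\Oh(1)}$
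bit operations. The ranges on each of the at most $b+1$ levels are
disjoint, which proves the complexity bound.

At the leaves we obtain $d_k$ and $d_k'$ with absolute error
$\Gamma^{-c_1b}$. These numbers are at least $\Gamma^{-1}$ by
(\ref{eq:bounds}), so their relative error is at most
$\Gamma^{1-c_1b}$. For sufficiently large $c_1$, the first claim follows
from (\ref{eq:Q}) and (\ref{eq:coefficients}).

For $B=I$, equations (\ref{eq:Q}) and (\ref{eq:Phi}) express $Q$ as a
product of at most $2b+2$ block-diagonal matrices. Their blocks are the
two triangular factors in (\ref{eq:Phi}), the numbers $d_k^{-1/2}$, and
signs. Each factor has norm $\Gamma^{\Oh(1)}$. By Lemmas~\ref{le:sum}
and~\ref{le:solve}, it or its transpose can be applied in
$n\,b^{\Oh(1)}$ bit operations with an error of at most
$\Gamma^{\Oh(1)-c_1b}$ times the norm of the argument. The error of the
whole product is at most $\Gamma^{\Oh(b)-c_1b}$, where the implied
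constant does not depend on $c_1$. This is below $2^{-b}$ for
sufficiently large $c_1$.
\end{proof}

\begin{corollary}[Least squares]
Let $f_1,\dots,f_n$ be data with $\sum_iw_if_i^2\leq1$, let $k\leq n$,
and let $P$ be the polynomial of degree less than $k$ that minimizes
$\sum_iw_i(P(x_i)-f_i)^2$. Its coefficients in the orthonormal basis and
the vector $(\sqrt{w_i}P(x_i))_i$ can be computed with error $2^{-b}$ in
$n\,b^{\Oh(1)}$ bit operations.
\end{corollary}

\begin{proof}
Apply $Q^*$ to $(\sqrt{w_i}f_i)_i$, keep the first $k$ entries, and
apply $Q$, using Theorem~\ref{th:total} with a few additional bits.
\end{proof}

\section{Band matrices}

To tridiagonalize a band matrix, we first diagonalize it and then apply
Theorem~\ref{th:total}. The first step is the divide-and-conquer method
with fast summation due to Gu and Eisenstat \cite{GE95}; see \cite{So24}
for an analysis of the tridiagonal case in exact arithmetic. We include
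the argument because we need a bound on the bit complexity.

\begin{lemma}[Rank-one update]\label{le:rankone}
Let $\Lambda\in\R^{N\times N}$ be diagonal with $\|\Lambda\|\leq4$, let
$\|z\|\leq2$, and let $\eta=2^{-\mu}\leq1/N$. There are an orthogonal
matrix $W$ and a diagonal matrix $\Lambda'$ with
\[
  \|\Lambda\pm zz^*-W\Lambda'W^*\|=\Oh(N\eta)
\]
such that computing $\Lambda'$, and applying $W$ or $W^*$ to a vector of
norm at most $2$ with error $\eta$, takes $N\mu^{\Oh(1)}$ bit operations.
\end{lemma}

\begin{proof}
Changing signs if necessary, we consider $\Lambda+zz^*$. We sort the
diagonal entries and move them by at most $N\eta$ to multiples
$a_1<\dots<a_N$ of $\eta$. We also round each $z_i$ to a non-zero
multiple of $\eta$, after which $\|z\|\leq3$. This changes the matrix by
$\Oh(N\eta)$.

The eigenvalues $\lambda_j$ of the modified matrix are the zeros of
\[
  \psi(\lambda):=1+\sum_i\frac{z_i^2}{a_i-\lambda}.
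\]
There is one in each interval $(a_j,a_{j+1})$ and one in $(a_N,a_N+9]$.
Its orthogonal eigenvector matrix is
\[
  W_{ij}=\frac{z_i}{(a_i-\lambda_j)\sqrt{\psi'(\lambda_j)}}.
\]
If $a_i$ is the pole closest to $\lambda_j$, all other poles have a
distance of at least $\eta/2$ from $\lambda_j$. Thus
$\eta^2/|a_i-\lambda_j|\leq1+18/\eta$, and
$|a_i-\lambda_j|\geq\eta^3/19$. Moreover, $\psi'\geq\eta^2/400$ on all
of the intervals above.

We bisect these intervals simultaneously, after removing the points
within $\eta^3/32$ of a pole. Each round evaluates $\psi$ at all trial
points by Lemma~\ref{le:sum}, applied to the poles and trial points
after an affine transformation. An evaluation error $\epsilon$ can give
a wrong sign only within $400\epsilon/\eta^2$ of the zero. For any
constant $c$, we therefore obtain the $\lambda_j$ with error $\eta^c$ in
$\Oh(\mu)$ rounds with $\Oh(\mu)$ bits.

Using these approximations changes $W$ by $\eta^{c-\Oh(1)}$. One more
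fast summation gives $\psi'(\lambda_j)$, and each product with $W$ or
$W^*$ takes another one.
\end{proof}

\begin{theorem}[Complexity, band reduction]
Let $n\leq2^b$, and let $A\in\R^{n\times n}$ be symmetric with
$\|A\|\leq1$ and $A_{ij}=0$ for $|i-j|>m$, where $m\geq1$. Let $f$ be a
unit vector. In $n\,m^2\,b^{\Oh(1)}$ bit operations, reading $\Oh(b)$
bits of each input number, we can compute a symmetric tridiagonal matrix
$T$ such that
\[
  \|V^*AV-T\|\leq2^{-b},\qquad\|Ve_1-f\|\leq2^{-b}
\]
for an orthogonal matrix $V$. Products of $V$ or $V^*$ with a unit
vector can then be computed with error $2^{-b}$ in $n\,m\,b^{\Oh(1)}$
bit operations.
\end{theorem}

\begin{proof}
We may assume $m\leq n$. Let $\eta=2^{-\mu}$, with $\mu=\Oh(b)$ to be
chosen. For a range $\tau$, the matrix $A|_{\tau\times\tau}$ differs
from its block-diagonal part by at most $m$ terms
\[
  e_ia^*+ae_i^*=\tfrac12(e_i+a)(e_i+a)^*-\tfrac12(e_i-a)(e_i-a)^*.
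\]
Here $i$ is one of the last $m$ indices of $\tau_1$, and $a$ is the part
of the $i$-th column in $\tau_2$. These are at most $2m$ updates
$\pm zz^*$ with $\|z\|\leq1$, and all intermediate matrices have norm at
most $3$.

We diagonalize the two diagonal blocks recursively and carry out the
updates by Lemma~\ref{le:rankone}. Before each update we transform $z$
by the orthogonal factors constructed so far. These form at most $2mb$
block-diagonal layers, so the transformation takes
$\#\tau\,m\,b^{\Oh(1)}$ bit operations. The total is
$n\,m^2\,b^{\Oh(1)}$.

The factors $W$ are exactly orthogonal, so the errors made in applying
them and the backward errors of the at most $2mn$ updates are only
added. We obtain a diagonal matrix $\Lambda$ and an orthogonal matrix
$U$ in product form with $\|A-U\Lambda U^*\|\leq n^{\Oh(1)}b\,\eta$. For
large enough $\mu$, this error bound also keeps all arguments within the
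norm bounds of Lemma~\ref{le:rankone}.

We move the diagonal entries $\lambda_i$ of $\Lambda$ to distinct
multiples of $\eta$, and we approximate $U^*f$ by a vector $\hat f$ whose
entries are non-zero multiples of $\eta$. Then we apply
Theorem~\ref{th:total}, with $\Oh(\mu)$ bits, to the nodes
$3/2+\lambda_i/16$ and the weights $\hat f_i^2$. Let
\[
  V:=U\diag(\sign\hat f_i)\,Q,
\]
and let $T$ be the computed approximation of $16J-24I$. We have
$Ve_1=U\hat f/\|\hat f\|$, and both errors in the claim are at most
$n^{\Oh(1)}b\,\eta$. A choice of $\mu=\Oh(b)$ makes them smaller than
$2^{-b}$. The bound for products follows from the product form of $U$
and Theorem~\ref{th:total}.
\end{proof}

\begin{remark}[Scope]
Theorem~\ref{th:total} bounds the forward error and depends on the
separation of the nodes through $b$. The result for band matrices bounds
the backward error and needs no separation of the eigenvalues. Both are
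asymptotic statements. Our estimates require a working accuracy of
$\Oh(b^4)$ bits, and we have neither optimized the powers of $b$ nor
carried out numerical experiments. Whether $\Oh(b)$ bits suffice for a
nearly linear algorithm is left open.
\end{remark}

\end{document}
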